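\documentclass{amsart}

\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}

\title[Generic singularities]{Generic singularities of embedded Lagrangian mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that along an embedded, rational, graded Lagrangian mean curvature flow in a compact Calabi-Yau surface, with generic initial condition, every singularity of multiplicity one is a neck pinch. In higher dimensions we bound the index of the cones with smooth link that can appear generically. The main tool is a comparison principle for pairs of flows, proved using Floer theory, which needs no control of their geometry at small scales.
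\end{abstract}

\maketitle

\section{Introduction}
Special Lagrangian submanifolds of a Calabi-Yau manifold $X$ are hard to construct. Thomas-Yau~\cite{TY02} proposed to find them using the mean curvature flow, which preserves Lagrangians by Smoczyk~\cite{Smoczyk}. By the work of Neves~\cite{Neves13}, finite time singularities cannot be avoided, and so the program, in the form given to it by Joyce~\cite{Joyce}, depends on continuing the flow through them. The first question is then which singularities survive a generic perturbation of the initial condition.

For graded Lagrangian surfaces, Neves~\cite{Neves07} showed that every tangent flow is a union of planes, possibly with multiplicities. Two distinct planes give rise to two kinds of singularities.
\begin{itemize}
\item {\bf Neck pinches}: the planes are transverse and have the same Lagrangian angle. Lotay-Schulze-Sz\'ekelyhidi~\cite{LSSz22} showed that the tangent flow is then unique, and that the flow can be continued. Sz\'ekelyhidi~\cite{Sz26} showed that neck pinches occur for open sets of initial conditions, so they cannot be perturbed away.
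\item {\bf Teardrops}: the planes meet along a line. In Joyce's picture these are caused by an obstruction to Floer cohomology, and they are not expected along embedded flows. This was confirmed in \cite[Theorem 6]{Sz26} for flows in $\C^2$, assuming that the teardrop is nondegenerate.
\end{itemize}
It is conjectured in \cite{LSSz22, Sz26} that no other singularities appear generically in two dimensions. A good deal is now known about singularities with a given tangent flow, see also Li-Sz\'ekelyhidi~\cite{LSz24}, Stolarski-Su~\cite{SS26} and Lotay-Oliveira~\cite{LO26}. These works leave open which tangent flows are generic.

The model for the conjecture is the flow of embedded surfaces in $\R^3$. There Colding-Minicozzi~\cite{CM12} identified the stable singularities, and Chodosh-Choi-Mantoulidis-Schulze~\cite{CCMS} showed how to avoid unstable ones of multiplicity one by perturbing the initial surface. Higher multiplicity was later excluded by Bamler-Kleiner~\cite{BK23}. The perturbation argument rests on the avoidance principle, and on the smoothness of the tangent flows. Neither is available in our setting.

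Our main result proves the conjecture for multiplicity one singularities of embedded flows, and shows that teardrops do not appear generically either. We say that a property holds for a \emph{generic} Lagrangian in a Hamiltonian isotopy class if it holds outside a countable union of nowhere dense sets in the $C^\infty$ topology. In particular it can be achieved by an arbitrarily small Hamiltonian perturbation. The other terms are recalled in Section~\ref{sec:lifts}.

\begin{thm}\label{thm:main}
Let $L$ be an embedded, rational, graded Lagrangian in a compact Calabi-Yau surface. The following holds for a generic $L_0$ in the Hamiltonian isotopy class of $L$. Suppose that the mean curvature flow $L_t$ is smooth and embedded for $t\in[0,T)$, and that $(x,T)$ is a singular point at which all tangent flows have multiplicity one. Then $(x,T)$ is a neck pinch.
\end{thm}

There is no assumption on the density, on the oscillation of the Lagrangian angle, or on the uniqueness of the tangent flow. By \cite[Theorem 1.2]{LSSz22} it follows that a generic flow, which is embedded until its first singular time, can be continued past that time as an immersed flow, unless a tangent flow of higher multiplicity appears.

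The method also applies in higher dimensions. For a special Lagrangian cone $\bC\subset\C^n$ with smooth connected link, define
\begin{equation}\label{eq:index}
I(\bC)=\sum_{0\leq d<2}(2-d),
\end{equation}
where $d$ runs over the degrees of the homogeneous harmonic functions on $\bC$, with multiplicity. For a plane $I=n+2$. For any other cone the constants and linear functions already contribute $2n+2$.

\begin{thm}\label{thm:higher}
Let $L$ be an embedded, rational, graded Lagrangian in a compact Calabi-Yau manifold of dimension $n\geq3$. The following holds for a generic $L_0$ in the Hamiltonian isotopy class of $L$. Suppose that $L_t$ is smooth and embedded for $t\in[0,T)$, and that the tangent flow at a singular point $(x,T)$ is unique, and is a multiplicity one cone $\bC$ with smooth link. Then either $\bC$ is a special Lagrangian union of two transverse planes, or the link of $\bC$ is connected and $I(\bC)\leq 2n+4$.
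\end{thm}

For instance this excludes a union of two $T^2$-cones in $\C^3$ meeting only at the origin, which is mentioned in \cite[Section 1.2]{LSz24} as a possible generalized neck pinch.

\begin{remark}
We do not prove the conjecture in full. We say nothing about tangent flows of higher multiplicity, which do occur for immersed flows (see Savas-Halilaj-Smoczyk~\cite{SHS}), nor about singularities that form after the flow has ceased to be embedded.
\end{remark}

We now describe the proof of Theorem~\ref{thm:main}. It is based on a dimension count. We lift the flow to a Legendrian flow in a circle bundle $Y\to X$. Its linearization is then the scalar heat equation. At a small scale $r$, a perturbation of degree $d$ is amplified by $r^{d-2}$. Each plane in the tangent flow carries one constant and two linear functions, so near $k$ planes the flow expands volumes in the space of initial conditions by $r^{-4k}$. On the other hand the singular point lies in $Y\times\R$, which has parabolic dimension $8$. We can therefore expect that generically $k\leq2$. Teardrops are borderline for this count, but we will see that embeddedness imposes one further condition on them.

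To carry this out we must estimate the difference of two flows near a singularity, with errors that are small compared to the difference itself. This is the main difficulty. Nothing is known about the two flows near the vertex of the cone. Nor can we join them by a family of flows and integrate the linearized equation, since the flows in between may become singular earlier.

The main new ingredient is a substitute for the avoidance principle. Given a function $h>0$, we push one Legendrian $\Lambda$ down and up by the Hamiltonian flow of $h$. We say that another Legendrian $\Lambda'$ is trapped between the two if the continuation map in filtered Floer cohomology factors through $\Lambda'$. We show in Proposition~\ref{prop:comparison} that this property is preserved by the flow if $h$ is a supersolution of an ambient heat equation. Wherever the two flows are graphical it gives a pointwise bound on their difference. This lets us use barriers much as one would for hypersurfaces.

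Several of the ideas have earlier sources. The relation between Floer degrees and Lagrangian angles is the basis of the uniqueness theorem of Thomas-Yau~\cite{TY02} and its extensions \cite{IJS16, LSz24}. The evolution of actions along the flow is central to Joyce~\cite{Joyce}, see also Palmer-Woodward~\cite{PW}. Trapping is a weighted form of the interleavings used in quantitative symplectic topology \cite{BCS, KS}. Covering arguments were used for generic regularity by Figalli-Ros-Oton-Serra~\cite{FRS} and Chodosh-Mantoulidis-Schulze~\cite{CMS}, and invariant cones by Sun-Xue~\cite{SX}. Our counting is modeled on the volume estimates of hyperbolic dynamics \cite{BR}.

Section~\ref{sec:prelim} contains background material, and in Section~\ref{sec:structure} we describe the Legendrian flow near a singularity. We prove the comparison principle in Section~\ref{sec:comparison}, and apply it to the difference of two flows in Section~\ref{sec:separation}. Teardrops are studied in Section~\ref{sec:teardrop}, and the two theorems are proved in Section~\ref{sec:generic}.

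\section{Preliminaries}\label{sec:prelim}
\subsection{Legendrian lifts}\label{sec:lifts}
Let $X$ be a compact Calabi-Yau manifold of complex dimension $n\geq 2$, with Ricci flat K\"ahler form $\omega$, complex structure $J$ and parallel holomorphic volume form $\Omega$. Our Lagrangians are closed and connected. A grading of $L$ is a function $\theta$ with $\Omega|_L=e^{i\theta}dV_L$, and the mean curvature is then $\mathbf H=J\nabla\theta$. We call $L$ rational if for some $\hbar>0$ there is a principal $\R/\hbar\Z$-bundle $\pi:Y\to X$, with a connection form $\alpha$ satisfying $d\alpha=\pi^*\omega$, that has a flat section over $L$. Lagrangians that are rational in the sense of \cite{LSSz22, Sz26} have this property, as one sees by taking a power of the line bundle.

We fix $Y$, and view $\alpha$ as a contact form. By a \emph{brane} we mean a Legendrian $\Lambda\subset Y$ on which $\pi$ is injective, together with a grading of $L=\pi(\Lambda)$. The branes near $\Lambda$ are the graphs of 1-jets of small functions on $L$. The space of branes is thus locally the product of a Hamiltonian isotopy class with an interval. By the Kuratowski-Ulam theorem it is enough to prove our results for generic branes.

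The \emph{Hamiltonian} of an isotopy $\Lambda_t$ is the function $H_t=\alpha(\partial_t\Lambda_t)$, and the normal velocity of $L_t$ is $J\nabla H_t$. By a \emph{flow} we mean an isotopy of branes with $H_t=\theta$. These are the lifts of embedded mean curvature flows. Along a flow, $\theta$ satisfies the heat equation, and so does the Hamiltonian of any variation through flows.

For $h\in C^\infty(X)$ let $\phi_h:Y\to Y$ be the time one map of the lift $V$ of $J\nabla h$ with $\alpha(V)=h$. It preserves $\alpha$. Since $\Omega$ is parallel, along the trajectories of $V$ the angle of $\phi_{\tau h}\Lambda$ satisfies
\begin{equation}\label{eq:angle}
\partial_\tau\theta=\tr_{TL}\nabla^2h\leq\Delta^+h,
\end{equation}
where $\Delta^+h(p)$ denotes the largest trace of $\nabla^2h$ over an $n$-plane in $T_pX$.

We use Huisken's monotonicity formula~\cite{Hui90}, White's regularity theorem~\cite{White05} and the results of Neves~\cite{Neves07} in the compact setting through an isometric embedding of $X$, as in \cite[Section 9]{LSSz22}. The additional terms tend to zero under rescaling.

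\subsection{Floer cohomology in short action windows}
Besides branes we will use \emph{test spheres}. These are graded Legendrian spheres whose projection has a single transverse double point. Let $\hbar_0\leq\hbar$ be a lower bound for the length of the Reeb chords from any one of the Legendrians under consideration to itself. If they are all branes, then we can take $\hbar_0=\hbar$.

A \emph{chord} from $\Lambda_1$ to $\Lambda_2$, with \emph{action} $a\in\R$, consists of points $p_i\in\Lambda_i$ with $p_1=p_2+a$. Suppose that $L_1, L_2$ are transverse at $\pi(p_1)$. Then $TL_2$ is obtained from $TL_1$ by rotating an orthonormal basis through angles $\alpha_j\in(0,\pi)$, and the degree of the chord is $(\theta_1-\theta_2+\sum\alpha_j)/\pi$. In particular
\begin{equation}\label{eq:degree}
\theta_1<\theta_2\quad\text{at any chord of degree at most }0.
\end{equation}
If the $\Lambda_i$ move with Hamiltonians $H_i$, then the action changes at the rate $H_1-H_2$.

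For an interval $K=[b,a)$ of length less than $\hbar_0$, let $HF^*_K(\Lambda_1,\Lambda_2)$ be the cohomology of the Floer complex over $\Z/2$ generated by the chords with action in $K$. The differential raises degree and lowers action. For pairs that are not transverse one uses a small perturbation, assuming that $a,b$ are not actions. The set of actions is closed and nowhere dense, and there will always be room to adjust the endpoints, so we will not mention this again. We need the following standard properties.

\begin{prop}\label{prop:floer}
The following hold for windows of length less than $\hbar_0$.
\begin{itemize}
\item[(a)] There are natural maps $HF^*_{[b,a)}\to HF^*_{[b',a')}$ for $b\leq b'$ and $a\leq a'$. For a transverse pair, $HF^0_{[b,a)}\to HF^0_{[b,a')}$ is surjective if no chord of degree $0$ has action in $[a,a')$, and injective if no chord of degree $-1$ does.
\item[(b)] There are associative products, compatible with the natural maps,
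\[ HF^*_{[a-l,a)}(\Lambda_1,\Lambda_2)\otimes HF^*_{[a'-l,a')}(\Lambda_2,\Lambda_3)\to HF^*_{[a+a'-l,a+a')}(\Lambda_1,\Lambda_3). \]
\item[(c)] Let $\Gamma$ be an isotopy of branes from $\Lambda_1$ to $\Lambda_2$ with Hamiltonian $H_\tau$, and let $N(\Gamma)=\int\max(-H_\tau)\,d\tau$. For $a>N(\Gamma)$ there are continuation elements $\kappa(\Gamma)\in HF^0_{[b,a)}(\Lambda_1,\Lambda_2)$, compatible with the natural maps. They are multiplicative under concatenation, and invariant under homotopies with fixed endpoints through isotopies with $N<a$. Multiplication by $\kappa$ of a constant isotopy is the natural map.
\end{itemize}
\end{prop}

These are the usual constructions of filtered Floer theory (see \cite{Seidel}, and \cite{BCS, KS} for the action estimates). The use of short windows goes back to Chekanov~\cite{Chekanov} and Oh~\cite{Oh}, and to Akaho~\cite{Akaho} for immersions. Let us recall why no further assumption on the Lagrangians is needed. One counts holomorphic polygons, and for $\kappa$ half planes with moving boundary condition, whose boundary arcs lift continuously to the Legendrians. The area of a polygon is the total action of its inputs minus that of its output, and a moving boundary adds at most $N(\Gamma)$. So every curve that enters into the definitions and identities above has area less than the length of the window. On the other hand any bubble tree contains a sphere, or a disc with boundary on one of the Lagrangians and at most one corner. Its area is congruent modulo $\hbar$ to zero or to the length of a Reeb chord, so it is at least $\hbar_0$. There is therefore no bubbling, and generic domain dependent almost complex structures give transversality. The last claim in (a) follows from the long exact sequence.

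\subsection{Frames}
For each $p\in X$ we fix Darboux coordinates $y\in\C^n$ centered at $p$, in which $J$ and $\Omega$ are standard at the origin. We can arrange that they have a uniform size and uniform bounds, and that locally they depend smoothly on $p$. We trivialize $Y$ over the chart so that
\[ \alpha=d\zeta-\lambda,\qquad \lambda=\frac12\sum_j\big(\mathrm{Im}\,y_j\,d\,\mathrm{Re}\,y_j-\mathrm{Re}\,y_j\,d\,\mathrm{Im}\,y_j\big). \]
Note that $\lambda$ vanishes on Lagrangian cones. Let $\varrho\in C^\infty(X)$ be a nondecreasing function of $|y|^2$, equal to $|y|^2$ near $p$ and constant outside of the chart.

Given $p$, a time $t_0$ and a scale $r$, we rescale by dividing lengths by $r$, and dividing $\zeta$, actions, and the function $h$ in $\phi_h$ by $r^2$. We keep the same letters for the rescaled quantities, and write
\[ s=\frac{t-t_0}{r^2},\qquad q=\frac{\varrho}{r^2},\qquad W=(1+q)^2. \]
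In the rescaled metric $|\nabla^2q|\leq C$ and $|\nabla q|^2\leq Cq$ on all of $X$. It follows that there is a constant $C_0>1$, depending only on $X$, such that
\begin{equation}\label{eq:super}
(\partial_s-\Delta^+)\big(q+C_0(s+2)\big)^2\geq1\quad\text{ for }s\geq-1.
\end{equation}

A \emph{model} is a collection $\bC_1,\ldots,\bC_k$ of special Lagrangian cones with smooth connected links. If $n=2$ we take $\bC_i=\R^2$. We write $\bC$ for their disjoint union, with the vertices removed. We fix dilation equivariant Weinstein neighborhoods of the $\bC_i$, using $\C^n=T^*\R^n$ for the plane $\R^n$. A function on $\bC_i$ with small derivatives then has a Legendrian graph in $\C^n\times\R$.

A \emph{frame} $F$ consists of $p,t_0,r$ as above, together with $U_i\in U(n)$, $\theta_i\in\R$ and $\zeta_i\in\R/\hbar\Z$ for $i=1,\ldots,k$. The graph of a function on $\bC_i$ in the frame $F$ is its Legendrian graph in the rescaled chart, rotated by $U_i$ and translated along the fibers by $\zeta_i/r^2$.

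\begin{definition}
A flow is \emph{$\epsilon$-close} to the frame $F$ if $r<\epsilon$, the flow is defined for $s\in[-2,-\epsilon]$, and for these times there are functions $u_i$ on $\bC_i\cap\{\epsilon<|x|<2/\epsilon\}$ with
\[ \Vert u_i-\theta_is\Vert_{C^{\lfloor1/\epsilon\rfloor}}<\epsilon^3, \]
whose graphs lie in the flow, and contain all of its points over $\{2\epsilon<|y|<1/\epsilon\}$. We call these graphs the \emph{sheets}, and view $u=(u_1,\ldots,u_k)$ as a function on $\bC$.

The frame is \emph{$\gamma$-separated} if $|\theta_i|\leq1/\gamma$, and for each $i\neq l$ one of the following holds:
\begin{itemize}
\item[(i)] $\zeta_i$ and $\zeta_l$ have distance at least $\gamma$,
\item[(ii)] $\zeta_i=\zeta_l$ and $|\theta_i-\theta_l|\geq\gamma$,
\item[(iii)] the links of $U_i\bC_i$ and $U_l\bC_l$ have distance at least $\gamma$.
\end{itemize}
\end{definition}

If $\gamma$ is fixed and $\epsilon\to0$, then over compact subsets of $(\C^n\setminus\{0\})\times[-2,0)$ different sheets stay a definite distance apart in the rescaled $Y$, although their projections may nearly meet. Note also that $\partial_su=\theta$. So if two flows are $\epsilon$-close to the same frame, then $u'-u$ solves a linear parabolic equation, whose coefficients converge smoothly to those of the heat equation on $\bC$ as $\epsilon\to0$.

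\section{Singularities of multiplicity one}\label{sec:structure}
Let $\Lambda_t$ be a flow defined for $t\in[0,T)$. We consider points $(x,T)$ satisfying the following.
\begin{itemize}
\item[(\dag)] Either $n=2$ and all tangent flows at $(x,T)$ have multiplicity one, or $n\geq3$ and the tangent flow is unique, and is a multiplicity one cone with smooth link.
\end{itemize}
The next result describes the Legendrian flow near such a point. The idea of using $\zeta$ to separate sheets with different angles is due to Neves~\cite{Neves07}. See Chang-Qiu-Zhang~\cite{CQZ} for a Legendrian treatment, containing results close to (c) and (d).

\begin{prop}\label{prop:structure}
Assume (\dag). There is a model, and frames $F(r)$ centered at $(x,T)$ with scale $r$, in which $\theta_i,\zeta_i$ do not depend on $r$, with the following properties.
\begin{itemize}
\item[(a)] For any $\epsilon>0$ the flow is $\epsilon$-close to $F(r)$ once $r$ is small. In addition $U_i(r)-U_i(r')\to0$ if $r,r'\to0$ with bounded ratios.
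\item[(b)] For some $\gamma>0$ the frames are $\gamma$-separated, and for each $i,l$ the same alternative holds for all small $r$. If $n=2$, then the planes $U_i(r)\R^2$ have distance at least $\gamma$ from each other in the Grassmannian.
\item[(c)] If all $\bC_i$ are planes and the pairs $(\theta_i,\zeta_i)$ are distinct, then the sheets extend across the origin, they contain all of the rescaled flow over bounded sets, and $u_i-\theta_is\to0$ smoothly there as $r\to0$.
\item[(d)] If all $\bC_i$ are planes and the $\zeta_i$ are distinct, then $(x,T)$ is not singular.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1.} Take $r_m\to0$ such that the rescaled flows converge to a tangent flow $P_1\cup\ldots\cup P_k$. If $n=2$ the $P_i$ are distinct planes by \cite[Theorem A]{Neves07}, and if $n\geq3$ they are the cones over the components of the link. Let $Z$ be the union of the origin and the intersections $P_i\cap P_l$. By White's theorem the convergence is smooth away from $Z$ for $s<0$. On the Legendrians $d\zeta=\lambda$, and uniformly on bounded sets we have
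\begin{equation}\label{eq:zeta}
(\partial_s-\Delta)y=o(1),\qquad(\partial_s-\Delta)\zeta=\theta+o(1),\qquad|\nabla\zeta|=\tfrac12|y^\perp|+o(1).
\end{equation}
So on each component $A$ of $P_i\setminus Z$ we have $\theta\to\theta_A$ and $\zeta-b_{m,A}\to\theta_As$, for suitable constants $\theta_A$ and $b_{m,A}$.

We claim that $\theta_A$ and $b_{m,A}$ can be taken to depend only on $i$. This needs proof only when $n=2$ and $Z$ contains lines. Pass to a subsequence so that each difference $b_{m,A}-b_{m,A'}$ converges or tends to infinity. By \cite[Lemma 5.4]{Neves07} we can also assume that at some time $s<0$ we have $\mathbf H,y^\perp\to0$ locally in $L^2$, and so the same is true of $\nabla\theta$ and $\nabla\zeta$. It follows that for any smooth $\varphi\geq 0$ with compact support, the varifolds weighted by $\varphi(\theta,\zeta-b_{m,A})$ have a stationary limit. Hence the union of those $A'$ with $\theta_{A'}=\theta_A$ and $b_{m,A'}-b_{m,A}\to0$ is stationary. A Lagrangian plane in $\C^2$ containing a given line is determined by its angle. So along a ray in the boundary of $A$, the only other component that can belong to this union is the neighbor of $A$ in $P_i$, and by stationarity it must. This proves the claim, and we write $\theta_i,b_{m,i}$ for the constants.

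\emph{Step 2.} Let $z_m$ be points on the rescaled Legendrians at times $s_m\to s\leq0$, with $y(z_m)\to y_\infty$. We claim that along a subsequence there is an $i$ such that
\begin{equation}\label{eq:hausdorff}
y_\infty\in P_i,\qquad\zeta(z_m)-b_{m,i}\to\theta_is.
\end{equation}
Let $\varphi$ be a cutoff function of $(y,\zeta)$, equal to $1$ at $z_m$ and supported within distance $\eta$ of it. By \eqref{eq:zeta} we have $|(\partial_s-\Delta)\varphi|\leq C_\eta$. Writing $\rho$ for the backwards heat kernel centered at $(y(z_m),s_m)$, the monotonicity formula gives
\[ 1\leq2\int_{L_{s_m-\tau}}\varphi\rho+C_\eta\tau \]
for large $m$. Choose $\tau<\eta$ with $C_\eta\tau<1/2$. The support of $\varphi$ then carries a definite amount of area at time $s_m-\tau$, so it meets the flow outside of a fixed small neighborhood of $Z$. There Step 1 applies, and letting $\eta\to0$ we get \eqref{eq:hausdorff}.

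\emph{Step 3.} By Step 1, at each scale $2^{-m}$ the flow is described, up to errors tending to zero, by the components $P_i^m$ and angles $\theta_i^m$ of a tangent flow, and by points $\zeta_i^m\in\R/\hbar\Z$. The set of tangent flows is compact, so by (\dag) the components of any one of them are a definite distance apart. We can therefore match the labels at consecutive scales so that the distance from $P_i^m$ to $P_i^{m+1}$ tends to zero, $\theta_i^{m+1}-\theta_i^m\to0$, and $\zeta_i^{m+1}-\zeta_i^m=o(4^{-m})$. The angles of the tangent flows lie in a fixed finite set by \cite[Theorem A]{Neves07}, so $\theta_i^m$ is eventually a constant $\theta_i$. Summing a geometric series gives $\zeta_i^m=\zeta_i+o(4^{-m})$ for some $\zeta_i$. If $n\geq3$ we take $\bC_i=P_i$ and $U_i=1$. If $n=2$ we choose $U_i(r)$ inductively, mapping $\R^2$ to $P_i^m$ for $r\in(2^{-m-1},2^{-m}]$, with consecutive differences tending to zero.

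\emph{Step 4.} For $s<0$ the Legendrian cones $P_i\times\{\zeta_i/r^2+\theta_is\}$ with different pairs $(\theta_i,\zeta_i)$ are a definite distance apart. By \eqref{eq:hausdorff}, over compact subsets of $\C^n\times(-\infty,0)$ the rescaled flow therefore splits into separate flows, one for each pair. Each converges with multiplicity one to the union of the corresponding $P_i$. These cones meet only at the origin, since distinct Lagrangian planes in $\C^2$ with the same angle are transverse. Applying White's theorem to each of the separate flows gives (a) and (c), and (b) follows by compactness.

Finally, \eqref{eq:hausdorff} shows that any point of the Legendrian flow over the parabolic $r$-neighborhood of $(x,T)$ has $\zeta=\zeta_i+O(r^2)$ for some $i$. In the setting of (d) the flow thus splits into $k$ separate flows in a fixed neighborhood of $(x,T)$. Each has density one at $(x,T)$, and so it has bounded curvature.
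\end{proof}

\section{A comparison principle}\label{sec:comparison}
Let $\Lambda$ be a brane, and $h>0$ a smooth function on $X$. We write $\Lambda^\pm=\phi_{\pm h}\Lambda$, and let $\Gamma$ be the isotopy $\phi_{\tau h}\Lambda$ for $\tau\in[-1,1]$. Note that $N(\Gamma)\leq-2\min h$.

\begin{definition}\label{defn:trapped}
Let $0<E\leq\hbar/4$. A \emph{factorization} through a brane $\Lambda'$, with level $a$ and budget $E$, consists of classes
\[ e_-\in HF^0_{[-2E,a)}(\Lambda^-,\Lambda'),\qquad e_+\in HF^0_{[-2E,a)}(\Lambda',\Lambda^+), \]
such that $e_-e_+=\kappa(\Gamma)$ in $HF^0_{[-E,2a)}(\Lambda^-,\Lambda^+)$. Here we require $|a|<E/2$ and $2a>N(\Gamma)$. We say that $\Lambda'$ is \emph{$h$-trapped} near $\Lambda$ with budget $E$ if there is such a factorization with $a<0$.
\end{definition}

Any brane is $h$-trapped near itself with budget $\hbar/4$. The budget only serves to keep us below the bubbling threshold, and we will use up very little of it.

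\begin{prop}\label{prop:comparison}
Let $\Lambda_t,\Lambda_t'$ be isotopies of branes for $t\in[t_1,t_2]$, with Hamiltonians $H_t,H_t'$, and let $h_t$ be a smooth family of positive functions of $\varrho$. Let $m(t)$ be a continuous function which is strictly greater than $|H_t|$, $|H_t'|$ and $-\partial_th_t$. Assume that each of the ordered pairs $(\Lambda_t^-,\Lambda_t')$, $(\Lambda_t',\Lambda_t^+)$, $(\Lambda_t^-,\Lambda_t^+)$ satisfies the following.
\begin{itemize}
\item[$(*)$] At any point of $Y$ where the two Legendrians meet, and where their angles satisfy $\theta_1\leq\theta_2$, their Hamiltonians satisfy $H_1<H_2$.
\end{itemize}
If $\Lambda'_{t_1}$ is $h_{t_1}$-trapped near $\Lambda_{t_1}$ with budget $E$, then $\Lambda_{t_2}'$ is $h_{t_2}$-trapped near $\Lambda_{t_2}$ with any positive budget $E'<E-6\int_{t_1}^{t_2}m$.
\end{prop}
\begin{proof}
The maps $\phi_{h_t}$ commute and preserve $\varrho$, so the Hamiltonian of $\Lambda_t^\pm$ is
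\begin{equation}\label{eq:Hpm}
H_t^\pm=H_t\circ\phi_{\mp h_t}\pm\partial_th_t.
\end{equation}
Choose $\nu>0$ smaller than $E'/2$, than $\frac12\min h_t$ for all $t$, and than the absolute value of the level of the given factorization. By $(*)$ and compactness we can also assume that $H_1<H_2$ at every chord of the three pairs which has $\theta_1\leq\theta_2$ and action in $[-2\nu,2\nu]$. This persists under small perturbations.

We replace $\Lambda_t'$ and $\Lambda_t^+$ by their images under $\phi_{f_1}$ and $\phi_{f_2}$ for small functions $f_1,f_2$, and we extend the isotopy $\Gamma_t$ from $\Lambda_t^-$ to $\Lambda_t^+$ accordingly. By the theorems of Sard and Fubini, for suitable $f_1,f_2$ all three pairs are transverse for $t$ in an open set of full measure. Multiplying by continuation elements, we can pass between factorizations for the original and the perturbed branes with an arbitrarily small loss in level and budget. So we work with the perturbed branes, and decrease $E$ slightly.

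Let $E_t=E-6\int_{t_1}^tm$. Let $d(t)$ be the infimum of the levels $a\in(-\nu,\nu)$ of factorizations at time $t$ with budget $E_t$, and set $d(t)=\nu$ if there are none. We have $d(t_1)=-\nu$, and it is enough to show that $d$ is nonincreasing.

Let $t<t'$ and $c=\int_t^{t'}m$. We first show that
\begin{equation}\label{eq:lip}
d(t')\leq d(t)+3c.
\end{equation}
By \eqref{eq:Hpm}, the isotopies from $\Lambda^-_{t'}$ back to $\Lambda_t^-$, and from $\Lambda_t^+$ to $\Lambda_{t'}^+$, have $N<2c$. The isotopy from $\Lambda_t'$ to $\Lambda_{t'}'$ and its reverse have $N<c$. Given a factorization at time $t$ with level $a$, we multiply $e_\pm$ on both sides by the corresponding continuation elements, obtaining classes of level $a+3c$ at time $t'$. In their product the two middle factors cancel. So in the window $[-E_{t'},2a+6c)$ the product is $\kappa$ of the isotopy
\[ \Lambda^-_{t'}\longrightarrow\Lambda_\tau^-\overset{\Gamma_\tau}{\longrightarrow}\Lambda_\tau^+\longrightarrow\Lambda^+_{t'} \]
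with $\tau=t$. For all $\tau\in[t,t']$ this isotopy has $N<4c-2\nu<2a+6c$, so the product equals $\kappa(\Gamma_{t'})$. This proves \eqref{eq:lip}.

Next suppose that the three pairs are transverse at time $t$, and $|d(t)|<\nu$. Then either $d(t)$ is the action of a chord of degree $0$ of one of the first two pairs, or $2d(t)$ is the action of a chord of degree $-1$ of the third pair. Otherwise take a factorization with level slightly above $d(t)$. By Proposition~\ref{prop:floer}(a) the classes $e_\pm$ lift to a level slightly below $d(t)$, and by the injectivity statement their product is still $\kappa(\Gamma_t)$. This contradicts the definition of $d(t)$.

There are finitely many such chords, and they depend smoothly on the time nearby. By \eqref{eq:degree} and the choice of $\nu$ their actions are strictly decreasing. Hence $d'(t)\leq0$ if the derivative exists. The same is true where $d=\pm\nu$, since these are extreme values. By \eqref{eq:lip} the function $d(t)-3\int_{t_1}^tm$ is nonincreasing, so $d$ is differentiable almost everywhere, and $d(t')-d(t)\leq\int_t^{t'}d'\leq0$.
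\end{proof}

\begin{remark}\label{rem:use}
We will verify $(*)$ in two ways.
\begin{itemize}
\item[(a)] If $\Lambda_t,\Lambda_t'$ are flows, and $\partial_th>\Delta^+h$ on $X$, then $(*)$ holds. Indeed \eqref{eq:angle} and \eqref{eq:Hpm} give $H^-<\theta^-$ and $H^+>\theta^+$, while $H'=\theta'$. Note that $h$ need not be small, and that the curvatures of the flows play no role.
\item[(b)] If $\Lambda_t$ is constant, then $(*)$ holds at any point where $\partial_th>0$, provided that $|H'|<\partial_th$ if the point lies on $\Lambda'_t$. In particular we can always increase $h$, with an arbitrarily small loss of budget. Also, if $\Lambda'$ is joined to $\Lambda$ by an isotopy over $[0,1]$ with $|H'|<h$, then taking $h_t=(1+t)h$ shows that $\Lambda'$ is $2h$-trapped near $\Lambda$, with any budget less than $\hbar/4-6\max|H'|$.
\end{itemize}
\end{remark}

We next show that trapping gives pointwise bounds on the sheets. It is important that only the local values of $h$ matter, since our barriers will be very large far from the singularity.

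\begin{lemma}\label{lem:reading}
Consider a sequence of pairs of flows, each pair being $\epsilon_m$-close to a $\gamma$-separated frame, where $\epsilon_m\to0$. Let $\delta_m\to0$, and let $\Phi$ be a fixed positive smooth function. Suppose that at times $s_m\to s\in[-1,0)$, in rescaled units, $\Lambda'_m$ is $\delta_m\Phi(q)$-trapped near $\Lambda_m$, with unrescaled budget at least $\hbar/20$. If $x_m\to x_\infty\in\bC$, then for large $m$
\[ |u'_m-u_m|(x_m,s_m)\leq2\delta_m\Phi(|x_\infty|^2). \]
\end{lemma}
\begin{proof}
We drop the index $m$, and write $h=\delta\Phi(q)$, $h_0=\delta\Phi(|x_\infty|^2)$ and $K=[-2h_0,2h_0)$. In local coordinates $\xi$ on $\bC$ centered at $x_m$, let $g=(c^2-|\xi|^2)^{3/2}$ for $|\xi|\leq c$. The graphs of $u-c^3\pm g$ fit together along $|\xi|=c$ to form a test sphere $S$, whose shortest Reeb chord has length $2c^3$. We fix $c$ so small that the chords from $S$ to the other sheets have actions bounded away from zero. For large $m$ the length of $K$ is less than $2c^3$, and less than the rescaled budget.

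For $|\tau|\leq1$ the relevant sheet of $\Lambda^\tau=\phi_{\tau h}\Lambda$ is the graph of $u+\tau h+O(\delta^2)$. It has one transverse chord from $S$ near the maximum of $g$, with action $-\tau h_0+o(\delta)$. All other chords have actions bounded away from zero. So $HF^*_K(S,\Lambda^\tau)$ is one dimensional, and the natural map to a slightly shifted window is an isomorphism.

For $\tau<\tau'$ the isotopy from $\Lambda^\tau$ to $\Lambda^{\tau'}$ has $N<0$, so its continuation element maps $HF^*_K(S,\Lambda^\tau)$ to $HF^*_K(S,\Lambda^{\tau'})$. Composing with the reverse isotopy gives the natural map to the window $K+2(\tau'-\tau)\max h$. So if $\tau'-\tau$ is small enough, the map is an isomorphism. Subdividing $[-1,1]$ we find that
\[ \kappa(\Gamma):HF^*_K(S,\Lambda^-)\to HF^*_K(S,\Lambda^+) \]
is an isomorphism. By assumption it factors through $HF^*_K(S,\Lambda')$. There is therefore a chord from $S$ to $\Lambda'$ with action in $[-2h_0,2h_0]$.

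Since $u'-u\to0$ in $C^2$, the only chord with such a small action is the one at the maximum of $g-c^3-(u'-u)$. Its action is at least the value $-(u'-u)(x_m)$ of this function at $\xi=0$. Hence $(u'-u)(x_m)\geq-2h_0$. The upper bound follows in the same way using the graphs of $u+c^3\pm g$.
\end{proof}

\section{The difference of two flows}\label{sec:separation}
In this section we fix a model, and show that the difference of two flows close to the same frame is governed by the heat equation on $\bC$.

Let $G=(4\pi)^{-n/2}e^{-|x|^2/4}$. The drift Laplacian on $\bC$ has discrete spectrum (see \cite[Section 2.2]{LSz24}), so there are solutions $Q_j(x,s)$ of the heat equation, parabolically homogeneous of degree $d_j$, such that the $Q_j(\cdot,-1)$ form an orthogonal basis of $L^2(G)$. By separation of variables, those with $d_j\leq2$ are spanned by homogeneous harmonic functions and by $|x|^2+2ns$ on each $\bC_i$. We label them $Q_1,\ldots,Q_D$, and choose $\sigma\in(0,1]$ so that all the others have $d_j\geq2+\sigma$. For $0<\mu\leq1/4$ let $M$ be the diagonal $D\times D$ matrix with entries $\mu^{d_j-2}$. Then
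\begin{equation}\label{eq:det}
\Vert M^{-1}\Vert\leq1,\qquad\det M=\mu^{-I},\quad\text{where } I=I(\bC_1)+\ldots+I(\bC_k).
\end{equation}
Let $\psi_j^0$ be the multiple of $Q_j(\cdot,-1)G$ for which $\int Q_j(\cdot,-1)\psi^0_j=1$. On $\bC$ we write $W=(1+|x|^2)^2$.

\begin{lemma}\label{lem:linear}
Let $v$ solve the heat equation on $\bC\times[-1,0)$, attaining its initial value weakly, with $|v|\leq W$. Let $c_j=\int v(\cdot,-1)\psi_j^0$ for $j\leq D$. Then the corresponding coefficients of $v^+(x,s)=\mu^{-2}v(\mu x,\mu^2s)$ are $Mc$, and
\[ |v^+|\leq C(|Mc|+\mu^\sigma)W\quad\text{ for }s\in[-2,-1], \]
where $C$ depends only on the model.
\end{lemma}
\begin{proof}
The vertices have zero capacity since $n\geq2$, so $v$ is a weak solution across them, and is given by its expansion in the $Q_j$. This gives the first claim. The Gaussian $L^2$-norm of $R=v-\sum_{j\leq D}c_jQ_j$ at time $s$ is at most $C|s|^{1+\sigma/2}$. Let $\rho=\max(|x|,|s|^{1/2})$. If $\rho\leq1/2$, we apply the monotonicity formula centered at $(x,s)$ to the subsolution $|R|$, starting at time $-4\rho^2$. With the Cauchy-Schwarz inequality this gives $|R(x,s)|\leq C\rho^{2+\sigma}$. If $\rho\geq1/2$ then $|R|\leq C\rho^4$ directly. The estimate follows by rescaling.
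\end{proof}

Since the flows are only graphical on an annulus, we replace the $\psi_j^0$ by \emph{test functions} $\psi_j\in C_c^\infty(\bC)$. We call them accurate if $\sum_j\int|\psi_j-\psi_j^0|W$ is small. For a flow that is sufficiently close to a frame $F$ we define
\[ a(\Lambda,F)=\left(\int_\bC u(\cdot,-1)\,\psi_j\right)_{j\leq D}\in\R^D. \]
We say that $\Lambda'$ is \emph{$\delta$-trapped near $\Lambda$ in the frame $F$} if at time $s=-1$, in the rescaled units of $F$, it is $\delta W$-trapped near $\Lambda$. Budgets are always given in unrescaled units.

\begin{prop}\label{prop:pair}
There is a constant $C_1$, depending on $X$ and the model, with the following property. Let $\gamma>0$, $0<\mu\leq1/4$ and $0<\eta\leq\mu^\sigma$, and fix test functions that are sufficiently accurate in terms of $\mu,\eta$. Then there is an $\epsilon_1>0$ as follows.

Let $F$ be a $\gamma$-separated frame with scale $r$. Let $F^+$ be obtained from $F$ by replacing $r$ with $\mu r$, and changing the $U_i$ by at most $\epsilon_1$. Let $\Lambda,\Lambda'$ be flows with $|\theta|<1/\gamma$ that are $\epsilon_1$-close to $F$, and set
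\[ A=a(\Lambda',F)-a(\Lambda,F),\qquad A^+=a(\Lambda',F^+)-a(\Lambda,F^+). \]
Suppose that $\Lambda'$ is $\delta$-trapped near $\Lambda$ in the frame $F$ with budget $E\geq\hbar/10$, where $0<\delta\leq\epsilon_1$. Then
\begin{itemize}
\item[(a)] $|A^+-MA|\leq\eta\delta$,
\item[(b)] $\Lambda'$ is $C_1(|A^+|+\mu^\sigma\delta)$-trapped near $\Lambda$ in the frame $F^+$, with budget $E-7r^2/\gamma$.
\end{itemize}
\end{prop}
\begin{proof}
We consider a sequence of such data with $\epsilon_1\to0$, and show that the conclusions eventually hold along a subsequence. We omit the index of the sequence.

\emph{Step 1.} By \eqref{eq:super} and Remark~\ref{rem:use}, we can apply Proposition~\ref{prop:comparison} with $h=\delta(q+C_0(s+2))^2$. It follows that $\Lambda'$ is $C_2\delta W$-trapped near $\Lambda$ for all $s\in[-1,-\epsilon_1]$, where $C_2=4C_0^2$. By Lemma~\ref{lem:reading} the functions $(u'-u)/\delta$ are locally uniformly bounded on $\bC\times[-1,0)$. Along a subsequence they converge to a solution $v$ of the heat equation with $|v|\leq2C_2W$. The convergence is smooth for $s>-1$. At $s=-1$ they converge weakly to the initial value of $v$, since the coefficients of their equations converge smoothly up to that time. Let $c$ and $v^+$ be as in Lemma~\ref{lem:linear}.

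At time $s=-\mu^2$ the corresponding sheets of the two flows differ by $O(\delta)$ in $C^2$. To first order the difference of their potentials is given by evaluating $\alpha$ on the displacement, so the small change of the $U_i$ affects it only by $o(\delta)$. Therefore
\[ A/\delta\to\int v(\cdot,-1)\psi,\qquad A^+/\delta\to\int v^+(\cdot,-1)\psi. \]
We have $|v^+|\leq2C_2\mu^{-2}W$. So for sufficiently accurate test functions these limits are within $\mu^2\eta/4$ of $c$ and $Mc$, respectively. This proves (a), and it shows that eventually $|Mc|\delta\leq|A^+|+\eta\delta$.

\emph{Step 2.} For (b) we must show that the difference of the flows does not concentrate at the vertex or at infinity. From now on we use the units of the scale $\mu r$. By Step 1, at $s=-2$ the brane $\Lambda'$ is $\delta\Phi_0$-trapped near $\Lambda$, where
\[ \Phi_0=3C_2\mu^{-2}(1+\mu^2q)^2>|v^+|. \]
Let $\beta=\mu^{3/n}$, and for $s\in[-2,-1]$ define
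\begin{align*}
B(q,s)&=\left(\frac{\beta^2}{\beta^2+s+2}\right)^{n/2}\exp\left(-\frac{q}{4(\beta^2+s+2)}\right),\\
\Phi(q,s)&=C_3(|Mc|+\mu^\sigma)\big(q+C_0(s+3)\big)^2+24C_2\mu^{-2}B(q,s).
\end{align*}
By Lemma~\ref{lem:linear} we can choose $C_3>12C_2$, depending only on $X$ and the model, so that $\Phi(\cdot,-2)>|v^+(\cdot,-2)|$. We also have
\begin{equation}\label{eq:bigger}
\Phi(q,-2)>\Phi_0(q)\quad\text{ if }q\leq\beta^2\text{ or }q\geq\mu^{-2}.
\end{equation}
Indeed in the first case $\Phi_0\leq12C_2\mu^{-2}$ and $B>1/2$, and in the second case $\Phi_0\leq12C_2\mu^2q^2$.

We keep the two branes fixed at time $s=-2$, and apply Proposition~\ref{prop:comparison} to the linear interpolation $h$ from $\delta\Phi_0$ to $\delta\Phi(\cdot,-2)$. In the regions in \eqref{eq:bigger} the condition $(*)$ holds by Remark~\ref{rem:use}(b). Over the compact annulus $\beta^2\leq q\leq\mu^{-2}$, the sheets of $\Lambda^\pm$ are the graphs of $u\pm h+O(\delta^2)$, while those of $\Lambda'$ are the graphs of $u+\delta v^++o(\delta)$. Since $h/\delta$ exceeds $|v^+|$ by a definite amount, and sheets with different labels are far apart, the three Legendrians are eventually disjoint over the annulus. So $(*)$ holds there too, and $\Lambda'$ is $\delta\Phi(\cdot,-2)$-trapped near $\Lambda$.

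\emph{Step 3.} In flat space $B$ is a multiple of the $n$-dimensional heat kernel, and it satisfies $\partial_sB\geq\Delta^+B$. The rescaled metrics converge to the flat one, and $B$ decays rapidly in $q$, so $(\partial_s-\Delta^+)B\geq-o(1)$ uniformly on $X$. Together with \eqref{eq:super} this gives $\partial_s\Phi>\Delta^+\Phi$. By Remark~\ref{rem:use}(a), at time $s=-1$ the brane $\Lambda'$ is $\delta\Phi(\cdot,-1)$-trapped near $\Lambda$. By then $B\leq\beta^n=\mu^3$, so
\[ \delta\Phi(\cdot,-1)\leq C(|Mc|+\mu^\sigma)\delta W<C_1(|A^+|+\mu^\sigma\delta)W. \]

It remains to check the budget. We have followed the flows for an unrescaled time less than $r^2$, during which we can take $m=1/\gamma$, since $-\partial_th\leq O(\delta)$. The interpolation in Step 2 decreases the unrescaled $h$ by at most $O(\delta r^2)$. So the total loss is eventually less than $7r^2/\gamma$.
\end{proof}

\section{Teardrop singularities}\label{sec:teardrop}
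In this section we suppose that in Proposition~\ref{prop:structure} we have $n=k=2$ and $\theta_1\neq\theta_2$. By part (c), the rescaled flows consist of two smooth sheets over bounded sets. Since $L_t$ is embedded, the two planes in a tangent flow cannot be transverse. They therefore meet along a line, and span a hyperplane. We show that the flow approaches such hyperplanes at a definite rate. This is a quantitative form of \cite[Theorem 6]{Sz26}, and the idea of studying the height over the hyperplane comes from \cite{LSSzAncient}.

We extend the linear functions in the chart at $x$ to $X$ using a fixed cutoff, and define
\[ \cE(r)=r^{1/2}+\min_{w}\ \sup_{L_{T-r^2}}\frac{|w|}{r+\varrho/r}, \]
where $w$ runs over the linear functions of norm one. By the above, $\cE(r)\to0$ as $r\to0$.

\begin{prop}\label{prop:teardrop}
For all sufficiently small $r$ we have $\cE(r)\leq r^{1/5}$.
\end{prop}
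\begin{proof}
Let $w_r$ attain the minimum. Let $m(r)\in\R^2$ consist of the integrals of $G\,w_r/r$ over the two sheets at scale $r$ and time $s=-1$, in a ball whose radius tends to infinity slowly enough as $r\to0$. Then $|m(r)|\leq C\cE(r)$. We claim that there is a constant $C_4$ such that for each fixed $\mu\leq1/4$, as $r\to0$,
\begin{align}
|m(\mu r)|&=\mu^{-1}|m(r)|+o(\cE(r)),\label{eq:m}\\
\cE(\mu r)&\leq C_4|m(\mu r)|+C_4\mu^{1/2}\cE(r).\label{eq:E}
\end{align}

It is enough to prove this along a subsequence of any sequence $r\to0$. We rescale by $r$, so that the flows converge to $P_1\cup P_2$, and we write $\cE=\cE(r)$. Along the rescaled flow $|(\partial_s-\Delta)w_r|\leq Cr$ and $(\partial_s-\Delta)q\geq-C$. The maximum principle gives $|w_r|\leq C\cE(1+q)$ for $s\in[-1,0)$. So on the two sheets $w_r/\cE$ converges to solutions $v_i$ of the heat equation on $P_i$, with $|v_i|\leq C(1+|y|^2)$. For $s\in[-1/2,0)$ we can write
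\[ v_i=c_i+l_i(y)+O(|y|^2+|s|), \]
where the $l_i$ are linear, and $m(r)/\cE\to c=(c_1,c_2)$.

Let $e$ be a unit vector along $P_1\cap P_2$. The limit of the $w_r$ vanishes on the hyperplane $P_1+P_2$. At any fixed time, the projections of the two sheets to this hyperplane meet transversely along a curve that converges to $\R e$. Since $L_t$ is embedded, the values of $w_r$ on the two sheets differ at every point of this curve. It follows that $v_1-v_2$ does not change sign along $\R e$. Comparing the points $\pm\mu e$ at time $-\mu^2$ we get
\[ |l_1(e)-l_2(e)|\leq C(|c|/\mu+\mu). \]
By Proposition~\ref{prop:structure}(b) there is then a linear function $l$ on $\C^2$ with $|l|\leq C$, which equals $l_1$ on $P_1$, and is within $C(|c|/\mu+\mu)$ of $l_2$ on $P_2$. At time $-\mu^2$ we eventually have
\[ |w_r-\cE l|\leq C\cE\,(|c|/\mu+\mu)\,(\mu+q/\mu). \]
For $q\leq1$ this follows from the expansion of the $v_i$, and for $q\geq1$ from the bound $C\cE q$ for the left hand side. Since $(\mu r)^{1/2}\leq\mu^{1/2}\cE$, this shows
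\begin{equation}\label{eq:E2}
\cE(\mu r)\leq C(|c|/\mu+\mu^{1/2})\cE.
\end{equation}
Both $w_r$ and $w_{\mu r}$ are therefore $O(\cE)$ on the sheets in the unit ball at time $-\mu^2$. As $P_1$ and $P_2$ span a hyperplane, we have $w_{\mu r}=\pm w_r+O(\cE)$. Linear functions have zero Gaussian average on $P_i$, so $m(\mu r)/\cE\to\pm c/\mu$. This proves \eqref{eq:m}, and with \eqref{eq:E2} also \eqref{eq:E}.

Now fix $\mu$ with $4C_4\mu^{3/2}\leq1$ and $2C_4\mu^{1/4}\leq1$. Suppose that $\cE(r)\leq2C_4|m(r)|$ for some small $r$. Then $|m(\mu r)|\geq|m(r)|/(2\mu)$ by \eqref{eq:m}, and \eqref{eq:E} gives $\cE(\mu r)\leq2C_4|m(\mu r)|$. Iterating, we find that $|m(\mu^jr)|\to\infty$, which is impossible. So $2C_4|m(r)|<\cE(r)$ for all small $r$. Now \eqref{eq:E} gives $\cE(\mu r)\leq\mu^{1/4}\cE(r)$, and hence $\cE(r)=O(r^{1/4})$.
\end{proof}

\section{Generic initial conditions}\label{sec:generic}
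We can now carry out the dimension count. In the setting of Proposition~\ref{prop:structure}, let $I$ be as in \eqref{eq:det}, and let $k_0$ be the number of distinct points among the $\zeta_i$.

\begin{prop}\label{prop:count}
For a generic initial brane, at every point satisfying (\dag) we have
\begin{equation}\label{eq:count}
I\leq2n+2+2k_0.
\end{equation}
In addition, if $n=k=2$ and $k_0=1$, then $\theta_1=\theta_2$.
\end{prop}
\begin{proof}
Call a brane bad if its flow has a point satisfying (\dag) at which one of the conclusions fails. If \eqref{eq:count} fails, let $\vartheta=I-(2n+2+2k_0)>0$. If the second conclusion fails, which we call the teardrop case, then equality holds in \eqref{eq:count}, and we let $\vartheta=1/5$.

\emph{Step 1: choice of constants.} Fix a model, a value of $k_0$ and a rational $\gamma>0$. Let $C_*$, depending only on $n,k$, bound the number of points of an $\epsilon'$-separated subset of $U(n)^k$ in a ball of radius $3\epsilon'$, for any $\epsilon'$. Let $C_1$ be as in Proposition~\ref{prop:pair}, increased if necessary in a way that depends only on the model (see Step 2). Choose $\mu\leq 1/4$ and then $\eta\leq\min(\mu^\sigma,1/(4C_1))$ so that
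\begin{equation}\label{eq:constants}
4C_1\mu^\sigma<1,\qquad2C_*\mu^\vartheta<1,\qquad(1-2C_1\eta)^D\geq1/2.
\end{equation}
Next fix sufficiently accurate test functions. In the teardrop case we choose them in a particular way. The solutions of degree two on $\R^2$ are $\frac12x\cdot Bx+s\tr B$ for symmetric matrices $B$, and the corresponding coefficients of $u$ are $\frac12\int x_l\,\partial_{l'}u\,G$. We take as the degree two components of $a$ the symmetric matrices
\begin{equation}\label{eq:B}
(B_i)_{ll'}=\frac12\int_{\R^2}x_l\,\partial_{l'}u_i\,\chi G,\qquad i=1,2,
\end{equation}
where $\chi$ is a radial cutoff function supported in a large annulus, normalized so that $\frac12\int x_1^2\chi G=1$. Integrating by parts, we see that these are given by test functions that can be made arbitrarily accurate.

Proposition~\ref{prop:pair} now gives $\epsilon_1$. Choose $\epsilon\leq\epsilon_1$ so that $2C_1|a(\Lambda',F)-a(\Lambda,F)|\leq\epsilon_1$ for any two flows that are $\epsilon$-close to $F$. Finally choose $\epsilon'$ much smaller than $\epsilon$.

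By Propositions~\ref{prop:structure} and \ref{prop:teardrop}, the bad branes are covered by countably many sets $\cS$ of the following kind. There are data as above, and a scale $r_0>0$, such that each $\Lambda\in\cS$ comes with frames $F_\Lambda(r)$ for $r\leq2r_0$, centered at a point $(x_\Lambda,T_\Lambda)$, and:
\begin{itemize}
\item[(1)] We have $|\theta|<1/\gamma$ on $\Lambda$. Proposition~\ref{prop:structure}(b) holds with $2\gamma$ in place of $\gamma$. The alternative that holds for each pair of sheets, and the equalities among the $\zeta_i$, are the same throughout $\cS$.
\item[(2)] The flow is $\epsilon'$-close to $F_\Lambda(r)$, and $|U(r)-U(r')|<\epsilon'$ for $\mu r\leq r'\leq r$, where $U=(U_1,\ldots,U_k)$.
\item[(3)] As $\Lambda$ ranges over $\cS$, the point $x_\Lambda$ varies by less than $\epsilon'r_0$, the time $T_\Lambda$ by less than $\epsilon'r_0^2$, and $\theta_i$ and $U(r_0)$ by less than $\epsilon'$.
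\item[(4)] In the teardrop case $\cE(r)\leq r^{1/5}$ for $r\leq2r_0$.
\end{itemize}
When $n\geq3$ there may be uncountably many models. However (2) also holds, for small $r_0$, for any flow whose cones lie in a sufficiently small smooth neighborhood of the model. By separability, for each $\gamma$ and $k_0$, countably many such neighborhoods cover the models that violate \eqref{eq:count}.

It remains to show that each $\cS$ is nowhere dense. Suppose instead that $\cS$ is dense in a neighborhood of some $\Lambda_*\in\cS$. Let $t_*=T_{\Lambda_*}-r_0^2$.

\emph{Step 2: a family of initial conditions.} Choose functions $f_1,\ldots,f_D$ on the time $t_*$ slice of the flow of $\Lambda_*$, such that in the frame $F_{\Lambda_*}(r_0)$ we have $f_j=Q_j(\cdot,-1)$ near the supports of the test functions, and $|f_j|\leq CW$ everywhere. Here $C$ depends only on the model.

The values at time $t_*$ of the smooth solutions of the heat equation along this flow on $[0,t_*]$ are dense in $C^0$. Indeed, a measure that annihilates them gives a solution of the conjugate heat equation vanishing at time $0$, and this is zero by backward uniqueness \cite{LM}. So there are functions $g_j$ on $\Lambda_*$ whose evolutions are as close to the $f_j$ as we like at time $t_*$. Let $\Lambda^z$ be the graph of $\sum z_jg_j$ over $\Lambda_*$, for $z$ in a small ball $\mathcal B\subset\R^D$. The flows of the $\Lambda^z$ exist up to time $t_*$, and depend smoothly on $z$.

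Consider any frame $F_0$ with $t_0-r^2=t_*$, whose parameters are within $O(\epsilon')$ of those of $F_{\Lambda_*}(r_0)$ in rescaled units. Here we can disregard the $\zeta_i$, since they do not affect differences of potentials. If $\mathcal B$ is small, then the segment from $z$ to $z'$ gives an isotopy at time $t_*$ with Hamiltonian $\sum(z_j'-z_j)f_j$, up to an error that is a small multiple of $|z'-z|$. The Hamiltonian is also the derivative of the potential $u$. It follows that
\begin{equation}\label{eq:initial}
|a(\Lambda^{z'},F_0)-a(\Lambda^z,F_0)|>\tfrac12|z'-z|.
\end{equation}
By Remark~\ref{rem:use}(b), if $C_1$ is large enough in terms of the model, then $\Lambda^{z'}$ is $C_1|z'-z|$-trapped near $\Lambda^z$ in the frame $F_0$, with budget $\hbar/5$.

Let $J$ be a large integer, and let $\rho>0$ be so small that $(\mu^{-2}+1)^J\rho<\mu^J$. Choose at least $c\rho^{-D}$ points of $\mathcal B$ with mutual distances at least $\rho$. Replace each of the corresponding $\Lambda^z$ by an element of $\cS$, so close to it that the conclusions of the previous paragraph still hold for all pairs. Call the resulting finite set $\mathcal N\subset\cS$. From now on the constants $c,C$ do not depend on $J$ or $\rho$.

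\emph{Step 3: rounding the frames.} Let $\ell=\epsilon'\mu^Jr_0$. For $\Lambda\in\mathcal N$, round $x_\Lambda$ to a point $p$ in a fixed $\ell$-net of $X$, and round $T_\Lambda$ to $t_0\in\ell^2\Z$. Express the points $\zeta_i$ of the fiber over $x_\Lambda$ in the trivialization at $p$, and round them to a fixed $\ell^2$-net of $\R/\hbar\Z$. Use the angles $\theta_i$ of $\Lambda_*$, and set $r_j=\mu^j(t_0-t_*)^{1/2}$ for the scale of the $j$th frame. Finally round the matrices $U$ at this scale to a fixed maximal $\epsilon'$-separated subset of $U(n)^k$.

This assigns to $\Lambda$ a sequence of $\gamma$-separated frames $F_0,\ldots,F_J$, which we call its \emph{itinerary}. If $\epsilon'$ is small enough, the flow is $\epsilon$-close to each $F_j$, and $F_0$ is a frame as in Step 2. By (2), there are at most $C_*$ choices for $F_{j+1}$ given $F_j$. So the number of itineraries is at most
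\begin{equation}\label{eq:itin}
C\,\mu^{-(2n+2+2k_0)J}\,C_*^J.
\end{equation}

Suppose that $\Lambda\neq\Lambda'$ in $\mathcal N$ have the same itinerary, and let $A_j=a(\Lambda',F_j)-a(\Lambda,F_j)$. We claim that $A_j\neq0$, that $\Lambda'$ is $2C_1|A_j|$-trapped near $\Lambda$ in the frame $F_j$, and that for $j<J$
\begin{equation}\label{eq:cone}
|A_{j+1}-MA_j|\leq2C_1\eta|A_j|.
\end{equation}
The first two claims hold for $j=0$ by Step 2. If they hold for $j$, then Proposition~\ref{prop:pair}(a) gives \eqref{eq:cone}, so that $|A_{j+1}|\geq|A_j|/2$. By \eqref{eq:constants},
\[ C_1\big(|A_{j+1}|+2C_1\mu^\sigma|A_j|\big)<2C_1|A_{j+1}|, \]
and so Proposition~\ref{prop:pair}(b) completes the induction. The budget stays above $\hbar/10$, since the squares of the scales sum to $O(\epsilon'^2)$.

\emph{Step 4: volumes.} Fix an itinerary, and let $\mathcal N'\subset\mathcal N$ be the set of branes that have it. By \eqref{eq:cone} and Kirszbraun's theorem there are maps $\Psi_j=M+R_j$ on $\R^D$, where $R_j$ has Lipschitz constant $2C_1\eta$, such that
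\[ \Psi_j(a(\Lambda,F_j))=a(\Lambda,F_{j+1})\quad\text{ for all }\Lambda\in\mathcal N'. \]
By \eqref{eq:det} and \eqref{eq:constants}, each $\Psi_j$ is injective, has Jacobian at least $\mu^{-I}/2$, and has Lipschitz constant at most $\mu^{-2}+1$. By \eqref{eq:initial} the balls of radius $\rho/4$ around the points $a(\Lambda,F_0)$ are disjoint. The composition of the $\Psi_j$ maps them into the $\mu^J$-neighborhood of the set of points $a(\Lambda,F_J)$. If $V$ is an upper bound for the volume of this neighborhood, then
\[ |\mathcal N'|\,\rho^D\leq C(2\mu^I)^JV. \]
Summing over the itineraries using \eqref{eq:itin}, and recalling that $|\mathcal N|\geq c\rho^{-D}$, we get
\begin{equation}\label{eq:final}
1\leq C\left(2C_*\mu^{I-(2n+2+2k_0)}\right)^JV.
\end{equation}
The points $a(\Lambda,F_J)$ lie in a bounded set, so we can take $V=C$. If \eqref{eq:count} fails, then \eqref{eq:final} contradicts \eqref{eq:constants} for large $J$.

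In the teardrop case we get the same contradiction once we show that we can take $V=C\mu^{J/5}$. Let $\Lambda\in\mathcal N'$. Up to errors of order $\mu^J$, linear functions in the chart at $x_\Lambda$ are affine in the rescaled chart of $F_J$. So by (4), at time $s=-1$ in the frame $F_J$ there is an affine function $w$ with unit gradient which is $O(\mu^{J/5})$ on both sheets, over the support of $\chi$. On the $i$th sheet we can write
\[ w=w(0)+\xi_i\cdot x+\xi_i'\cdot\nabla u_i, \]
where $(\xi_i,\xi_i')$ are the components of $U_i^{-1}\nabla w$. Multiplying by $\frac12x_l\chi G$ and integrating, we obtain from \eqref{eq:B} that
\[ \xi_i+B_i\xi_i'=O(\mu^{J/5}). \]
This means that the two planes $U_i(\mathrm{graph}\,B_i)$ lie within $O(\mu^{J/5})$ of a common hyperplane.

The $B_i$ are small, so by (1) these planes are a definite distance apart. Choose linear symplectic coordinates, depending only on the $U_i$, in which they are graphs of bounded symmetric matrices $\tilde B_1,\tilde B_2$. Then $|\tilde B_1-\tilde B_2|\geq c$, while $\det(\tilde B_1-\tilde B_2)=O(\mu^{J/5})$. On $2\times2$ matrices the determinant has no critical point other than zero. Therefore $(B_1,B_2)$ lies within $O(\mu^{J/5})$ of a hypersurface, which depends only on $F_J$ and is uniformly smooth. This gives the bound on $V$.
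\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take a generic initial brane as in Proposition~\ref{prop:count}. All of the $\bC_i$ are planes, so $I=4k$. Since $(x,T)$ is singular, Proposition~\ref{prop:structure}(d) gives $k_0\leq k-1$. By \eqref{eq:count} we have $4k\leq6+2(k-1)$, so $k=2$ and $k_0=1$. The second conclusion of Proposition~\ref{prop:count} gives $\theta_1=\theta_2$. Every tangent flow is therefore a union of two distinct planes with the same angle, and such planes are transverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
If the link is connected, then $k=k_0=1$, and the claim is \eqref{eq:count}. Suppose that $k\geq2$, and let $n_i$ be the dimension of the linear span of $\bC_i$. Then $I(\bC_i)\geq2+n_i$, so \eqref{eq:count} gives
\[ n_1+\ldots+n_k\leq2n+2-2(k-k_0). \]
If a nonzero linear function $w$ vanishes on $\bC_i$, then $\bC_i$ is invariant under translation along $J\nabla w$. It is then smooth at the origin, and so it is a plane. Hence $n_i=2n$ unless $\bC_i$ is a plane. Since $3n>2n+2$, all of the $\bC_i$ must be planes. Proposition~\ref{prop:structure}(d) gives $k_0\leq k-1$, and so $k=2$. The two planes are transverse, as the link is smooth. If we had $\theta_1\neq\theta_2$, then by Proposition~\ref{prop:structure}(c) the Lagrangian $L_t$ would contain two smooth sheets that intersect, for $t$ close to $T$. This contradicts embeddedness.
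\end{proof}

The comparison principle in Proposition~\ref{prop:comparison} does not use multiplicity one. That assumption is needed to identify the limit of the difference of two flows with a solution of the heat equation on a fixed cone. Near a multiple plane one would have to work on a branched cover with moving branch points instead, and this seems to be the main remaining problem for embedded surfaces.

\begin{thebibliography}{99}

\bibitem{Akaho}
M.~Akaho.
\newblock Symplectic displacement energy for exact Lagrangian immersions.
\newblock arXiv:1505.06560.

\bibitem{BK23}
R.~H. Bamler and B.~Kleiner.
\newblock On the multiplicity one conjecture for mean curvature flows of surfaces.
\newblock arXiv:2312.02106.

\bibitem{BCS}
P.~Biran, O.~Cornea, and E.~Shelukhin.
\newblock Lagrangian shadows and triangulated categories.
\newblock {\em Ast\'erisque}, 426, 2021.

\bibitem{BR}
R.~Bowen and D.~Ruelle.
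\newblock The ergodic theory of Axiom A flows.
\newblock {\em Invent. Math.}, 29:181--202, 1975.

\bibitem{CQZ}
S.-C. Chang, H.~Qiu, and L.~Zhang.
\newblock Two-plane tangent flows and angle concentration for Legendrian and Lagrangian mean curvature flow.
\newblock arXiv:2612.01630.

\bibitem{Chekanov}
Yu.~V. Chekanov.
\newblock Lagrangian intersections, symplectic energy, and areas of holomorphic curves.
\newblock {\em Duke Math. J.}, 95:213--226, 1998.

\bibitem{CCMS}
O.~Chodosh, K.~Choi, C.~Mantoulidis, and F.~Schulze.
\newblock Mean curvature flow with generic initial data.
\newblock {\em Invent. Math.}, 237:121--220, 2024.

\bibitem{CMS}
O.~Chodosh, C.~Mantoulidis, and F.~Schulze.
\newblock Mean curvature flow with generic low-entropy initial data II.
\newblock arXiv:2309.03856.

\bibitem{CM12}
T.~H. Colding and W.~P. Minicozzi, II.
\newblock Generic mean curvature flow I: generic singularities.
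\newblock {\em Ann. of Math. (2)}, 175:755--833, 2012.

\bibitem{FRS}
A.~Figalli, X.~Ros-Oton, and J.~Serra.
\newblock Generic regularity of free boundaries for the obstacle problem.
\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 132:181--292, 2020.

\bibitem{Hui90}
G.~Huisken.
\newblock Asymptotic behavior for singularities of the mean curvature flow.
\newblock {\em J. Differential Geom.}, 31:285--299, 1990.

\bibitem{IJS16}
Y.~Imagi, D.~Joyce, and J.~Oliveira~dos Santos.
\newblock Uniqueness results for special Lagrangians and Lagrangian mean curvature flow expanders in $\mathbb{C}^m$.
\newblock {\em Duke Math. J.}, 165:847--933, 2016.

\bibitem{Joyce}
D.~Joyce.
\newblock Conjectures on Bridgeland stability for Fukaya categories of Calabi-Yau manifolds, special Lagrangians, and Lagrangian mean curvature flow.
\newblock {\em EMS Surv. Math. Sci.}, 2:1--62, 2015.

\bibitem{KS}
A.~Kislev and E.~Shelukhin.
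\newblock Bounds on spectral norms and barcodes.
\newblock {\em Geom. Topol.}, 25:3257--3350, 2021.

\bibitem{LSz24}
Y.~Li and G.~Sz\'ekelyhidi.
\newblock Singularity formations in Lagrangian mean curvature flow.
\newblock arXiv:2410.22172.

\bibitem{LM}
J.-L. Lions and B.~Malgrange.
\newblock Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques.
\newblock {\em Math. Scand.}, 8:277--286, 1960.

\bibitem{LO26}
J.~D. Lotay and G.~Oliveira.
\newblock The mean curvature blows up at nondegenerate neck pinch singularities of Lagrangian mean curvature flow.
\newblock arXiv:2609.31343.

\bibitem{LSSz22}
J.~D. Lotay, F.~Schulze, and G.~Sz\'ekelyhidi.
\newblock Neck pinches along the Lagrangian mean curvature flow of surfaces.
\newblock arXiv:2208.11054.

\bibitem{LSSzAncient}
J.~D. Lotay, F.~Schulze, and G.~Sz\'ekelyhidi.
\newblock Ancient solutions and translators of Lagrangian mean curvature flow.
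\newblock {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 140:1--35, 2024.

\bibitem{Neves07}
A.~Neves.
\newblock Singularities of Lagrangian mean curvature flow: zero-Maslov class case.
\newblock {\em Invent. Math.}, 168:449--484, 2007.

\bibitem{Neves13}
A.~Neves.
\newblock Finite time singularities for Lagrangian mean curvature flow.
\newblock {\em Ann. of Math. (2)}, 177:1029--1076, 2013.

\bibitem{Oh}
Y.-G. Oh.
\newblock Gromov-Floer theory and disjunction energy of compact Lagrangian embeddings.
\newblock {\em Math. Res. Lett.}, 4:895--905, 1997.

\bibitem{PW}
J.~Palmer and C.~Woodward.
\newblock Invariance of immersed Floer cohomology under Maslov flows.
\newblock {\em Algebr. Geom. Topol.}, 21:2313--2410, 2021.

\bibitem{SHS}
A.~Savas-Halilaj and K.~Smoczyk.
\newblock Lagrangian mean curvature flow of Whitney spheres.
\newblock {\em Geom. Topol.}, 23:1057--1084, 2019.

\bibitem{Seidel}
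P.~Seidel.
\newblock {\em Fukaya categories and Picard-Lefschetz theory}.
\newblock European Mathematical Society, Z\"urich, 2008.

\bibitem{Smoczyk}
K.~Smoczyk.
\newblock A canonical way to deform a Lagrangian submanifold.
\newblock arXiv:dg-ga/9605005.

\bibitem{SS26}
M.~Stolarski and W.-B. Su.
\newblock Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics.
\newblock arXiv:2607.03152.

\bibitem{SX}
A.~Sun and J.~Xue.
\newblock Generic dynamics of mean curvature flows with closed singularities.
\newblock arXiv:2104.03101.

\bibitem{Sz26}
G.~Sz\'ekelyhidi.
\newblock Generic neck pinch singularities along 2D Lagrangian mean curvature flow.
\newblock arXiv:2602.15771.

\bibitem{TY02}
R.~P. Thomas and S.-T. Yau.
\newblock Special Lagrangians, stable bundles and mean curvature flow.
\newblock {\em Comm. Anal. Geom.}, 10:1075--1113, 2002.

\bibitem{White05}
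B.~White.
\newblock A local regularity theorem for mean curvature flow.
\newblock {\em Ann. of Math. (2)}, 161:1487--1519, 2005.

\end{thebibliography}

\end{document}
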